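\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage{thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\newcommand{\Ot}{\tilde{O}}

\title{Breaking the $n^{2/3}$ Barrier for Fully Dynamic\\ Exact Distance Oracles in Planar Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A fully dynamic distance oracle answers distance queries in a graph whose edge weights are increased and decreased online. Fakcharoenphol and Rao (FOCS 2001) gave an exact oracle for $n$-vertex planar graphs with $\Ot(n^{2/3})$ time per update and per query. In the twenty-five years since, this bound has been improved only by logarithmic factors.

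We give the first polynomial improvement. For planar digraphs with non-negative real weights, we construct a deterministic exact oracle with $\Ot(n^{7/11})$ amortized update time, $\Ot(n^{7/11})$ worst-case query time and $\Ot(n)$ space. The main ingredient maintains the $k^2$ boundary-to-boundary distances of a piece with $k^2$ vertices in $\Ot(k^{7/4})$ amortized time per update, although every update may change almost all of them.
\end{abstract}

\section{Introduction}

A \emph{distance oracle} stores a graph so that the distance between any two vertices can be reported quickly. For planar graphs that do not change, oracles are now close to optimal. Le and Wulff-Nilsen~\cite{LW21}, improving on Thorup~\cite{Thorup04}, obtained linear space and constant query time for $(1+\epsilon)$-approximate distances in undirected planar graphs. For exact distances in planar digraphs, $n^{1+o(1)}$ space and polylogarithmic query time are possible~\cite{JACM23}, and Mozes and Prigan~\cite{MP26} showed how to build such an oracle in $n^{1+o(1)}$ time.

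The applications behind this work, such as routing in road networks, involve weights that change. Here much less is known. In the \emph{fully dynamic} problem we are given a planar digraph on $n$ vertices and an online sequence of operations. An \emph{update} sets the weight of one arc to any value in $[0,\infty]$, so arcs can be deleted and restored. A \emph{query} asks for the current distance from one vertex to another.

Fakcharoenphol and Rao~\cite{FR06} solved this problem in $\Ot(n^{2/3})$ time per operation.\footnote{$\Ot$ hides factors polylogarithmic in $n$.} They divide the graph into pieces of size $r$ and store, for each piece, the distances between its $O(\sqrt r)$ boundary vertices. An update recomputes one such table in $\Ot(r)$ time, and a query searches all tables in $\Ot(n/\sqrt r)$ time. Later work reduced the logarithmic factors and added operations~\cite{Klein05,KMNS17,GK18,MP26}, but the exponent stayed at $2/3$.

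\begin{question}\label{q:main}
Is there a fully dynamic exact distance oracle for planar graphs with update and query time $O(n^{2/3-\delta})$, for some constant $\delta>0$?
\end{question}

Abboud and Dahlgaard~\cite{AD16} showed that an exponent below $1/2$ would give a truly subcubic algorithm for all-pairs shortest paths. Das, Probst Gutenberg and Wulff-Nilsen~\cite{DPW22} reached $\Ot(\sqrt n)$ in two restricted settings: when all updates are known in advance, and when weights only decrease. Their work isolates online weight \emph{increases} as the obstacle. We overcome this obstacle and answer Question~\ref{q:main} positively.

\begin{theorem}\label{thm:main}
There is a deterministic fully dynamic exact distance oracle for $n$-vertex planar digraphs with non-negative real weights that has $\Ot(n^{7/11})$ amortized update time, $\Ot(n^{7/11})$ worst-case query time and $\Ot(n)$ space. Precisely, the preprocessing and any $t$ updates take $\Ot(n^{13/11}+t\,n^{7/11})$ time in total.
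\end{theorem}

Theorem~\ref{thm:main} is the case $r=n^{8/11}$ of the following trade-off, which lowers the update time of~\cite{FR06} from $\Ot(r)$ to $\Ot(r^{7/8})$ at the same query time.

\begin{restatable}{theorem}{Tradeoff}\label{thm:tradeoff}
For every $r\in[9,n]$ there is a deterministic fully dynamic exact distance oracle for $n$-vertex planar digraphs with non-negative real weights that has $\Ot(n)$ space and preprocessing time, answers a query in $\Ot(n/\sqrt r)$ time, and processes any $t$ updates in $\Ot(nr^{1/4}+t\,r^{7/8})$ total time.
\end{restatable}

We do not reach the exponent $1/2$, and the correct exponent remains open. As in~\cite{AD16,DPW22}, the underlying planar graph is fixed and only its weights change. We make no attempt to optimize logarithmic factors.

\paragraph{Model of computation.} We use a RAM with $\Theta(\log n)$-bit words. Weights are only added, subtracted and compared, at unit cost.

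\subsection{Techniques}

Think of a piece with $k$ boundary vertices and about $k^2$ vertices in all. When the weight of an arc $e$ decreases, each row of the $k\times k$ distance table is overwritten, on a few intervals, by a shifted copy of the row of $e$. Such a change has a description of size $\Ot(k)$, which is why decreases are cheap~\cite{DPW22}. An increase does the opposite. It removes a simple part of the table and may uncover $\Theta(k^2)$ unrelated numbers.

Our starting point is that an increase can uncover much but can \emph{destroy} little, because the part it removes is simple. Over a sequence of increases, the amount of new structure is therefore $\Ot(k)$ per increase, amortized. This accounting is in the spirit of the analysis of locally shortest paths by Demetrescu and Italiano~\cite{DI04}. It leaves two algorithmic problems.

The first is to locate the new structure. We show that the table can be repaired by probing a number of entries nearly proportional to the amount of new structure. This needs a way to certify an entire interval of a row from its two ends. When a piece has several holes, a shortest path may pass on either side of a hole, and the natural test fails. We detect this case by recording crossing parities in the lengths themselves.

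The second problem is to compute one entry quickly. An entry is a minimum over the vertices of the separator between two subpieces, and scanning the separator for $k$ entries already costs $k^2$. Moreover, a shortest path may cross the separator many times, so the separator vertices affected by an increase can form an arbitrary subset. We glue the two subpieces a window at a time, and treat each vertex of the window in one of three ways. Unaffected vertices are served by a snapshot that is refreshed only occasionally. Affected vertices whose distances agree, up to a shift, with those of many others are handled in groups. The remaining vertices are handled one by one, and a second potential function shows that they are seldom numerous.

\subsection{Related Work}

\paragraph{Approximate distances and reachability.} For undirected planar graphs, fully dynamic $(1+\epsilon)$-approximate oracles were given by Klein and Subramanian~\cite{KS98}, by Abraham, Chechik and Gavoille~\cite{ACG12}, and by Filtser, Goranci, Patel and Probst Gutenberg~\cite{FGPP24}, with time roughly $n^{2/3}$, $\sqrt n$ and $n^{o(1)}$ per operation, respectively. These oracles use approximation to make the boundary tables sparse. For dynamic planar reachability, see~\cite{DS07,KW26}.

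\paragraph{Tools.} We use several known tools and prove the versions we need. Lemma~\ref{lm:unimodal} is the usual Monge property of planar distances. Lemma~\ref{lm:vectors} uses hash-consing, as in~\cite{PT89,MSU97}. Lemma~\ref{lm:dijkstra} is the Dijkstra implementation of~\cite{FR06}, adapted to our representation. Trees of lower envelopes go back to Overmars and van Leeuwen~\cite{OvL81} and were applied to Monge matrices in~\cite{KMNS17}. We break ties as in~\cite{EFL18}.

\section{Proof Overview}

We decompose the graph recursively into connected \emph{pieces}. A piece communicates with the rest of the graph through its \emph{terminals}, and its \emph{table} holds the distances between them inside the piece. A piece is \emph{small} if it has at most $r$ vertices and at most $\sqrt r$ terminals. Precise definitions are in Section~\ref{sec:prelim}.

\paragraph{Step 1: Distance vectors.} In Section~\ref{sec:vectors} we store the rows and columns of tables so that they can be shifted, cut, joined and compared in $\Ot(1)$ time. Dijkstra's algorithm on a union of tables then takes time nearly linear in the number of terminals.

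\paragraph{Step 2: Weight increases.} Section~\ref{sec:increase} contains the main argument. For a piece $Q$, the quantity $\mu(Q)$ below measures the total size of the tables of $Q$ and its descendants. It is $\Ot(r)$ when $Q$ is small.

\begin{restatable}{theorem}{Increase}\label{thm:increase}
Let $Q$ be a small piece. The tables of $Q$ and of all its descendants can be built in $\Ot(\mu(Q))$ time. They can be maintained in $\Ot(\mu(Q))$ space under any online sequence of $t$ weight increases, in total time $\Ot(\mu(Q)\,r^{1/4}+t\,r^{7/8})$.
\end{restatable}

\paragraph{Step 3: Arbitrary updates.} In Section~\ref{sec:oracle} we divide the updates of each maximal small piece into phases of length $r^{3/8}$. An updated arc is deleted from the structure of Step 2. After each update, all arcs deleted in the current phase are put back temporarily, at cost $\Ot(\sqrt r)$ each. The idea of reducing to increases by means of cheap decreases is from~\cite{DPW22}.

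\section{Preliminaries}\label{sec:prelim}

We may assume that the input $G$ is a simple connected plane graph of maximum degree $3$, in which each edge has two opposite \emph{darts} with weights in $[0,\infty]$. To obtain this form, give missing darts weight $\infty$, connect the components by edges of weight $\infty$, and expand each vertex into a path of weight $0$. The size remains $O(n)$.

We use the standard fact that a sequence over $h$ symbols with no subsequence $x,y,x,y$, $x\ne y$, consists of at most $2h-1$ constant stretches.

\paragraph{Pieces and ports.} A \emph{decomposition} is a binary tree of connected induced subgraphs, called \emph{pieces}. The root is $G$, the leaves are single vertices, and the children $P_1,P_2$ of a piece $P$ partition its vertices. The edges between $P_1$ and $P_2$ form the \emph{seam} $\Gamma(P)$. Let $|P|$ be the number of vertices of $P$ and $b(P)$ the number of edges leaving $P$. Put
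\[
k_P=b(P)+2|\Gamma(P)|,\qquad \mu(Q)=\sum_{P\subseteq Q}k_P^2,
\]
where the sum is over $Q$ and its descendants, and leaves have empty seams.

We subdivide each edge $uv$ into a path $u,p,p',v$. The vertices $p,p'$ are \emph{ports}. The edge $pp'$ is a \emph{link} and inherits the weights of $uv$. The edges $up$ and $p'v$ are \emph{stubs} and have weight $0$. From now on, a piece consists of its vertices, all their stubs and ports, and the links of the edges with both ends in the piece. Only darts of links are ever updated.

\begin{restatable}[Decomposition Lemma]{lemma}{Decomp}\label{lm:decomp}
In $\Ot(n)$ time we can compute a decomposition, and a plane supergraph $G^+$ of the subdivided graph, with the following properties.
\begin{enumerate}[label=(\arabic*),noitemsep]
\item The depth is $O(\log n)$, and $|\Gamma(P)|=O(\sqrt{|P|})$ for every piece $P$.
\item Each seam is ordered and cut into $O(\log n)$ consecutive parts. For each part and each of the two children, $G^+$ has a path, called a \emph{spine}, that visits the child's ports on this part in order. The stubs of these ports leave the spine on one side and their links on the other. The spine edges are the only edges added.
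\item For every piece, its ports on the edges leaving it form $O(\log^2 n)$ subpaths of spines.
\item $\mu(Q)=\Ot(|Q|+b(Q)^2)$ for every piece $Q$.
\end{enumerate}
\end{restatable}

The proof is in Appendix~\ref{app:decomp}. Spine edges belong to no piece, and shortest paths never use them. By~(4), $\mu(G)=\Ot(n)$, and $k_P=\Ot(\sqrt r)$ for every piece $P$ contained in a small piece.

\paragraph{Regions and segments.} Let $P$ be a non-leaf piece and let $s=\lceil k_P^{1/4}\rceil$. Let $H_0$ consist of $P_1$, $P_2$ and the first link of $\Gamma(P)$. Divide the other links, in order, into at most $s$ \emph{windows} of at most $s^3$ links each. Adding the windows one at a time gives connected graphs $H_0\subseteq H_1\subseteq\cdots$, the last of which is $P$. These are the \emph{regions} of $P$. A leaf piece is also a region.

A \emph{terminal} of a region is a port of the region whose link is not in the region. It has degree one there. A \emph{segment} is a maximal subpath of a spine that consists of terminals, and an \emph{interval} is a subpath of a segment. Each segment of a region of $P$ is a segment of $P$ or a suffix of a spine of $\Gamma(P)$. Hence a region has $\Ot(1)$ segments.

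\paragraph{Anchors.} For each segment of $P$ and each spine of $\Gamma(P)$, choose a face of $G^+$ incident to the link of its last port. These $\Ot(1)$ faces are the \emph{anchors} of $P$. A suffix keeps the last port, so every segment of every region of $P$ has an anchor.

Fix a rooted spanning tree of the dual of $G^+$. For a face $f$ and an edge $g$, let $\tau_f(g)=1$ if the tree path from $f$ to the root crosses $g$, and $\tau_f(g)=0$ otherwise. This is an ancestor test and takes constant time. Two faces $f,f'$ lie on the same side of a simple cycle $Z$ if and only if the sums $\tau_f(Z)$ and $\tau_{f'}(Z)$ have the same parity.

\paragraph{Lengths.} Choose integers $z(e)$ on the darts of $G^+$, with opposite values on opposite darts, that sum to $1$ counterclockwise around each bounded face. Such values, of magnitude $O(n)$, are found by processing a dual spanning tree from its leaves to the outer face. The sum around a simple cycle is then plus or minus the number of enclosed faces, and so is not zero.

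The \emph{length} $\ell(e)$ of a dart of weight $w$ is the tuple $(0,w,1,z(e),\ldots)$ if $w<\infty$, and $(1,0,1,z(e),\ldots)$ otherwise. The dots stand for $\Ot(1)$ further coordinates. For each depth, they list the values $\tau_f(e)$ over the anchors $f$ of the piece of that depth containing $e$, padded with zeros. Tuples are added coordinatewise and compared lexicographically, in $\Ot(1)$ time. All lengths are positive, and the original distance can be read from the first two coordinates.

Shortest paths are unique in every region, for every choice of weights. Indeed, two shortest paths with the same ends visit their common vertices in the same order. If they differed, two of their subpaths would have equal length and form a simple cycle, whose $z$-sum would be zero. We write $\pi_H(u,v)$ for the shortest path in $H$ and $d_H(u,v)$ for its length.

\section{Distance Vectors}\label{sec:vectors}

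Every statement in this section also holds with all darts reversed, that is, with the roles of rows and columns exchanged.

A function $F$ on an interval is \emph{unimodal} if there are no $j_1<j_2<j_3<j_4$ such that $F(j_1),F(j_3)$ are both smaller, or both larger, than each of $F(j_2),F(j_4)$. This condition depends only on the cyclic order of the positions. It implies that each set $\{F<\theta\}$, and its complement, is a union of at most two intervals.

A \emph{source} in a region $H$ is either a vertex of $H$, or an interval $X$ together with offsets $c_x$ for some of its terminals. In the second case, its distance to $v$ is $\min_x (c_x+d_H(x,v))$.

\begin{lemma}\label{lm:unimodal}
Let $Y$ be an interval of $H$ and let $U,U'$ be sources. Suppose that those of them that are intervals are disjoint from each other and from $Y$. Then $d_H(U,\cdot)-d_H(U',\cdot)$ is unimodal on $Y$.
\end{lemma}
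\begin{proof}
For each of the intervals involved, draw a new vertex next to its spine, on the side of the links, and join it to the ports of the interval. Together with $H$ this is a plane graph. For a source, the new vertex has only outgoing darts, whose lengths are the offsets.

Let $F(v)=d_H(U,v)-d_H(U',v)$ for $v\in H$. By the triangle inequality, $F$ does not decrease along a shortest path from $U$, and does not increase along a shortest path from $U'$. Suppose that $F(j_1),F(j_3)<\theta\le F(j_2),F(j_4)$. Then the shortest paths from $U$ to $j_1,j_3$ are disjoint from those from $U'$ to $j_2,j_4$. The former contain a path that closes into a cycle through the new vertex of $Y$. This cycle separates $j_2$ from $j_4$, a contradiction. The other case is symmetric.
\end{proof}

\begin{lemma}\label{lm:vectors}
Vectors of lengths indexed by intervals can be stored so that each of the following operations takes $\Ot(1)$ time and leaves its arguments intact:
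\begin{enumerate}[label=(\alph*),noitemsep]
\item read an entry, add a constant, restrict to a subinterval, or concatenate vectors on adjacent intervals;
\item find a minimum entry;
\item compute a key, such that two vectors on the same interval have equal keys if and only if their difference is constant;
\item given $u,v$ with $u-v$ unimodal, compute the set $\{u<v\}$ and the vector $\min(u,v)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Number the ports so that each spine is numbered consecutively. A vector on a dyadic range is represented by its first entry and a \emph{node}. All ranges of size one share a single node. The node of a larger range is the triple consisting of the nodes of its two halves and the difference between their first entries. A balanced search tree ensures that each triple is created only once. By induction, two vectors have the same node if and only if they differ by a constant. Each node also stores the position of a minimum and its value relative to the first entry. A vector on a general interval is stored on the $O(\log n)$ maximal dyadic ranges of the interval. Unused nodes are freed by reference counting. This gives (a)--(c).

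For (d), let $F=u-v$. By (c) and binary search, we can find from any position the nearest position, in either direction, at which $F$ has a different value. Suppose $F$ is not constant, and take adjacent positions $a,a'$ with $F(a)<F(a')$. Traverse the interval cyclically from $a'$, moving away from $a$. The positions with $F>F(a)$ form a prefix of this traversal, which we find by binary search. On this prefix $F$ first weakly increases and then weakly decreases, since a valley together with $a$ would violate unimodality. A maximum is found by binary search, comparing the value at a position with the next different value. A minimum is found in the same way. Finally, $F$ is monotone on each of the two cyclic arcs between them, so two more binary searches give $\{F<0\}$. The vector $\min(u,v)$ is assembled by (a).
\end{proof}

The \emph{table} of a region $H$ stores, for each terminal $i$, the row $d_H(i,\cdot)$ and the column $d_H(\cdot,i)$, as one such vector per segment. Operations on rows and columns are always performed segment by segment.

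\begin{lemma}\label{lm:envelope}
Suppose we are given $h$ vectors $c_a+d_H(u_a,\cdot)$ on an interval, where $u_1,\ldots,u_h$ are any vertices of $H$. The least index attaining their minimum changes $O(h)$ times along the interval. The minimum and these indices can be computed in $\Ot(h)$ time.
\end{lemma}
\begin{proof}
By Lemma~\ref{lm:unimodal}, the sequence of indices has no subsequence $a,b,a,b$. Compute the minimum of each half of the vectors recursively. Overlay the two partitions, and apply Lemma~\ref{lm:vectors}(d) on each of the $O(h)$ resulting intervals.
\end{proof}

When the length of a dart $e=(p,p')$ is about to increase, we say that the distance $d_H(u,v)$ is \emph{touched} if $e\in\pi_H(u,v)$. An untouched distance keeps its value and its shortest path. If $e\in H$, then $d_H(u,v)$ is touched exactly when, before the increase,
\begin{equation}\label{eq:touched}
d_H(u,v)=d_H(u,p)+\ell(e)+d_H(p',v).
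\end{equation}
The left side never exceeds the right side. Lemmas~\ref{lm:unimodal} and~\ref{lm:vectors}(d) therefore give the following.

\begin{corollary}\label{cor:touched}
For every vertex $u$ of $H$, the terminals $j$ with $d_H(u,j)$ touched form $\Ot(1)$ intervals. They can be found in $\Ot(1)$ time from $d_H(u,p)$ and the vectors $d_H(u,\cdot)$ and $d_H(p',\cdot)$.
\end{corollary}

\begin{lemma}\label{lm:dijkstra}
Suppose we are given the tables of some disjoint regions, and in each region a set of terminals that is a union of $\Ot(1)$ intervals. Form a network from the distances within each of these sets, together with some explicitly listed vertices and darts. Single-source distances in this network can be computed in $\Ot(N)$ time, where $N$ is the number of vertices plus the number of listed darts.
\end{lemma}
\begin{proof}
Cover the pairs of distinct terminals of each set by rectangles $X\times Y$, where $X$ and $Y$ are disjoint intervals. Use one rectangle for each ordered pair of the given intervals, and recursive halving within each interval. Each terminal occurs in $\Ot(1)$ rectangles.

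We run Dijkstra's algorithm, writing $\delta(x)$ for the distance of a settled vertex $x$. Listed darts are handled as usual. For a rectangle $X\times Y$ we keep the vector $E=\min_x(\delta(x)+d_H(x,\cdot))$ on $Y$, taken over the settled $x\in X$. We also keep a set of \emph{used} positions of $Y$, initially empty. Each maximal interval of unused positions is in the priority queue, keyed by its minimum in $E$. When it is extracted, the position of that minimum becomes used, the interval is split there, and the terminal is settled unless it already was.

When a further $x\in X$ is settled, we update $E$ by Lemmas~\ref{lm:unimodal} and~\ref{lm:vectors}(d). The positions where $E$ decreases form at most two intervals. None of these positions is used, because a used position $y$ has $E(y)\le\delta(x)$. Hence at most two keys change, and the rectangle costs $\Ot(|X|+|Y|)$ in total.
\end{proof}

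\begin{corollary}\label{cor:cone}
Let $H$ be a region of a piece $P$ that is contained in a small piece, and let $u\in H$. Given the tables of the proper descendants of $P$, the distances in $H$ between $u$ and all terminals of the children of $P$ can be computed in $\Ot(\sqrt r)$ time.
\end{corollary}
\begin{proof}
Start with the two children, and repeatedly replace the piece containing $u$ by its children until it is a leaf. This gives $O(\log n)$ pieces with $\Ot(\sqrt r)$ terminals. Apply Lemma~\ref{lm:dijkstra}, listing that leaf and the links of $H$ between the pieces explicitly.
\end{proof}

\section{Maintaining Tables under Weight Increases}\label{sec:increase}

This section proves Theorem~\ref{thm:increase}, restated here.

\Increase*

Most of the work concerns a single window. Fix a piece $P\subseteq Q$, let $s=\lceil k_P^{1/4}\rceil$, and let $H\subset H'$ be consecutive regions of $P$. Write $d,\pi$ for distances and shortest paths in $H$, and $d',\pi'$ for those in $H'$. Let $T$ be the set of terminals of $H'$. Let $K$ be the set of ports of the window, which we call \emph{sites}. The terminals of $H$ are the disjoint union of $T$ and $K$. Both sets are unions of $\Ot(1)$ intervals, and
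\[
|T|\le s^4,\qquad |K|\le 2s^3 .
\]

\begin{lemma}\label{lm:window}
Suppose the table of $H$ is maintained for us. Suppose also that, with each increase of a dart $e$, we receive the old distances in $H$ and $H'$ between the ends of $e$ and $T\cup K$. Then the table of $H'$ can be built in $\Ot(s^7)$ time, and maintained in $\Ot(s^7)$ additional space under $t$ increases in $\Ot(s^9+ts^6)$ total time.
\end{lemma}

We describe how to maintain the rows. A second copy of the structure, with all darts reversed, maintains the columns.

For $i,j\in T$ and $x\in K$, put $A[i,x]=d'(i,x)$ and $B[x,j]=d(x,j)$. The \emph{winner} of a path starting at $i$ is the head of its last dart that lies on a link of the window, or $i$ if there is no such dart. After its winner, the path stays in $H$. Therefore
\begin{equation}\label{eq:product}
d'(i,j)=\min\Big\{d(i,j),\ \min_{x\in K}\big(A[i,x]+B[x,j]\big)\Big\}.
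\end{equation}
Let $w_i(j)$ be the winner of $\pi'(i,j)$. Shortest paths are unique and sites have degree one in $H$, so exactly one term of~\eqref{eq:product} attains the minimum. It is the term of $w_i(j)$, where $d(i,j)$ counts as the term of $i$.

We compute all columns of $A$ at the start, and again after every increase. Lemma~\ref{lm:dijkstra}, applied to $K$ and the links of the window, gives $d'(y,x)$ for all $x,y\in K$ in $\Ot(|K|^2)$ time. Then $A[\cdot,x]=\min_{y\in K}(d(\cdot,y)+d'(y,x))$ is obtained from Lemma~\ref{lm:envelope}. The total time is $\Ot(s^6)$. The initial rows of $H'$ follow from~\eqref{eq:product} and Lemma~\ref{lm:envelope} in $\Ot(|T||K|)=\Ot(s^7)$ time.

\subsection{Computing a single entry}

A \emph{probe} asks for the current values of $d'(i,j)$ and $w_i(j)$. Evaluating~\eqref{eq:product} directly takes $\Ot(s^3)$ time. We save a factor of $s$.

\begin{lemma}\label{lm:probe}
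Probes can be answered in $\Ot(s^2)$ time by a structure that takes $\Ot(s^7)$ time to build, uses $\Ot(s^7)$ space, and processes $t$ increases in $\Ot(s^8+ts^6)$ total time.
\end{lemma}
\begin{proof}
Cut the segments of $T$ into $\Ot(s^3)$ \emph{blocks} of at most $s$ consecutive terminals. Two sites $x,y$ are \emph{$A$-equivalent on a block $I$} if $A[\cdot,x]-A[\cdot,y]$ is constant on $I$. They are \emph{$B$-equivalent on $I$} if $B[x,\cdot]-B[y,\cdot]$ is constant on $I$. An equivalence class is \emph{heavy} if it has more than $s$ sites, and \emph{light} otherwise. Each block has $O(s^2)$ heavy classes. After every increase we recompute all classes in $\Ot(s^6)$ time, by sorting the keys of Lemma~\ref{lm:vectors}(c).

From time to time we take a \emph{snapshot} $A_0,B_0$ of $A,B$. A pair $(I,x)$ is \emph{$A$-marked} if some entry $A[i,x]$ with $i\in I$ has been touched since the last snapshot. It is \emph{$B$-marked} if the same holds for some $B[x,j]$ with $j\in I$. For each $j\in T$ we also record the intervals of sites $x$ for which $B[x,j]$ has been touched since the snapshot. By Corollary~\ref{cor:touched}, each increase adds $\Ot(1)$ intervals for each $j$, and all this information can be updated in $\Ot(s^6)$ time.

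Let $L$ be the number of $A$-marked pairs $(I,x)$ such that $x$ is in a light $A$-class of $I$, plus the corresponding number for $B$. We take a snapshot at the start. We take a new one, and clear all marks and recorded intervals, as soon as $s$ increases have passed since the previous one or $L>s^5$.

\paragraph{The data structure.} We keep three kinds of vectors.
\begin{enumerate}
\item \emph{Unmarked sites.} Let $i\in T$ lie in block $I$. We keep a balanced binary tree over each of the intervals that make up $K$. A tree node stores the minimum of the vectors $A_0[i,x]+B_0[x,\cdot]$ over those sites $x$ below it for which $(I,x)$ is not $A$-marked. The two children of a tree node correspond to sources on disjoint intervals of $H$. By Lemma~\ref{lm:unimodal}, applied to the lengths at the time of the snapshot, and Lemma~\ref{lm:vectors}(d), a tree node is computed from its children in $\Ot(1)$ time. All trees are built at the snapshot in $\Ot(|T||K|)=\Ot(s^7)$ time. Removing a newly marked site from one tree takes $\Ot(1)$ time, so all removals until the next snapshot also take $\Ot(s^7)$ time.

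\item \emph{Heavy classes.} For each block $I$, with first terminal $i_0$, and each heavy $A$-class $C$ of $I$, we compute $\min_{x\in C}(A[i_0,x]+B[x,\cdot])$. For any $i\in I$, the difference $A[i,x]-A[i_0,x]$ is the same for all $x\in C$. Adding it gives $\min_{x\in C}(A[i,x]+B[x,\cdot])$. Symmetrically, for each block with first terminal $j_0$ and each of its heavy $B$-classes $C$, we compute $\min_{x\in C}(A[\cdot,x]+B[x,j_0])$. We use Lemma~\ref{lm:envelope} in $H$ for the former, and in the reverse of $H'$ for the latter. This takes $\Ot(|K|)$ time per block and $\Ot(s^6)$ in total.

\item \emph{Marked light sites.} For each $i\in T$, in block $I$, we compute the minimum of $A[i,x]+B[x,\cdot]$ over the sites $x$ that are $A$-marked and in a light $A$-class on $I$. Symmetrically, for each $j\in T$, we compute the minimum of $A[\cdot,x]+B[x,j]$ over the sites that are $B$-marked and in a light $B$-class on the block of $j$. By Lemma~\ref{lm:envelope} this takes $\Ot(|T|+sL)=\Ot(s^6)$ time.
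\end{enumerate}
The vectors of the second and third kinds use the current $A$ and $B$, and are recomputed after every increase.

\paragraph{Answering a probe.} Let $i\in I$ and $j\in J$, for blocks $I,J$. The sites $x$ for which $B[x,j]$ is untouched since the snapshot form $\Ot(s)$ intervals. We cover these intervals exactly by $\Ot(s)$ nodes of the trees of $i$, and read their vectors at $j$. We also evaluate the $O(s^2)$ heavy $A$-classes of $I$ and heavy $B$-classes of $J$, the vectors of the third kind for row $i$ and column $j$, and $d(i,j)$. We return the smallest value.

Each value read equals a current term of~\eqref{eq:product}. Conversely, every site $x$ is accounted for. If $(I,x)$ is $A$-marked, or if $B[x,j]$ has been touched, then $x$ is covered by a vector of the second or third kind. Otherwise it is covered by the trees. The winner is supplied by Lemma~\ref{lm:envelope}, or is found by descending a tree. The time is $\Ot(s^2)$.

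\paragraph{Bounding the time.} Each increase costs $\Ot(s^6)$ and each snapshot costs $\Ot(s^7)$. The lemma therefore follows from Claim~\ref{clm:snapshots}.
\end{proof}

\begin{claim}\label{clm:snapshots}
The number of snapshots during $t$ increases is $\Ot(s+t/s)$.
\end{claim}
\begin{proof}
At most $t/s$ snapshots are taken because $s$ increases have passed. It remains to count those caused by $L>s^5$. For a block $I$ and a set $S\subseteq K$, let
\[
\psi_I(S)=\sum_{C}\min(|C\cap S|,s),
\]
where $C$ ranges over the $A$-classes of $I$. Let $\Psi$ be $\sum_I\psi_I(K)$ plus the corresponding sum for $B$. Then $0\le\Psi\le\Ot(s^6)$.

Consider a period of $t'$ increases between two snapshots. Let $S_I$ be the set of sites that are not yet $A$-marked on $I$. Their columns have not changed on $I$, so $\psi_I(S_I)$ changes only when sites leave $S_I$. In one increase, the sites that are touched in \emph{every} row of $I$ all lie in a single class, by~\eqref{eq:touched}. Their departure lowers $\psi_I(S_I)$ by at most $s$. Any other departing site lowers it by at most $1$. Such a site is touched in some but not all rows of $I$, and by Corollary~\ref{cor:touched} this happens to each site in only $\Ot(1)$ blocks. Hence an increase lowers $\sum_I\psi_I(S_I)$ by $\Ot(s^4)$.

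At the start of the period, $S_I=K$. At its end, $\psi_I(K)$ is at least $\psi_I(S_I)$ plus the number of marked sites in light classes, because light classes are counted in full. The same argument applies to $B$. So over the period, $\Psi$ grows by at least $L-\Ot(t's^4)$, where $L$ is taken just before the marks are cleared. Summing over all periods, the number of periods that end with $L>s^5$ is $\Ot(s^6+ts^4)/s^5$.
\end{proof}

\subsection{Certifying an interval from its ends}

Let $[a,b]$, with $a<b$, be an interval in a segment $Y$ of $H'$, and let $i\in T\setminus[a,b]$. The paths $\pi'(i,a)$ and $\pi'(i,b)$ share a prefix and are disjoint after it. Their remaining parts, together with the spine from $a$ to $b$, form a simple cycle of $G^+$. We call this cycle the \emph{fan} $Z_i(a,b)$. Terminals have degree one, so the fan contains no terminal of $H'$ outside $[a,b]$.

The \emph{inside} of the fan is the side on which the stubs leave the spine. Thus the stubs of the ports strictly between $a$ and $b$ are inside. The rest of the spine of $Y$, and the links of all ports of $Y$, are outside. In particular, the anchor of $Y$ is outside.

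We say that $[a,b]$ is \emph{plain} for $i$ if all anchors of $P$ are outside $Z_i(a,b)$. Equivalently, the sums $\tau_f(Z_i(a,b))$ have the same parity for all anchors $f$ of $P$. The common prefix cancels modulo $2$, so these parities can be read from $d'(i,a)$, $d'(i,b)$ and precomputed prefix sums along the spine. Given the two distances, plainness is tested in $\Ot(1)$ time.

\begin{lemma}\label{lm:certify}
Let $[a,b]$ be plain for $i$.
\begin{enumerate}[label=(\alph*),noitemsep]
\item If $w_i(a)=w_i(b)$, then $w_i$ is constant on $[a,b]$.
\item Suppose $[a,b]$ is also plain for $i'\in T\setminus[a,b]$. If $d'(i,\cdot)-d'(i',\cdot)$ has the same value at $a$ and $b$, then it is constant on $[a,b]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z=Z_i(a,b)$ and $a<j<b$. A path in $H'$ from a vertex outside $Z$ to $j$ ends with the stub of $j$, which is inside. It cannot pass through a port of $[a,b]$ on the way. It therefore meets $Z$ at a vertex of $\pi'(i,a)$ or $\pi'(i,b)$.

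(a) Let $x$ be the common winner. The two paths coincide up to $x$ and then stay in $H$, so $Z$ consists of edges of $H$ and the spine of $[a,b]$. We claim that every terminal of $H$ not in $[a,b]$ is outside $Z$. Such a terminal has degree one in $H$, so it is not on $Z$. If it lies in the segment of $H$ containing $Y$, it is outside along with the rest of that spine. Any other segment of $H$ is disjoint from $Z$, and so lies on the same side as its anchor, which is outside.

Now let $y=w_i(j)$. By the claim, $y$ is outside $Z$, so $\pi(y,j)$ meets $Z$ at a vertex $v$ of $\pi(x,a)$ or $\pi(x,b)$. The path $\pi'(i,v)$ is a prefix of $\pi'(i,a)$ or $\pi'(i,b)$, so its winner is $x$. It is also a prefix of $\pi'(i,j)$, so its winner is $y$. Hence $y=x$.

(b) By the same reasoning applied to the segments of $H'$, the terminal $i'$ is outside $Z$. So $\pi'(i',j)$ contains a vertex $v$ of $\pi'(i,c)$ for some $c\in\{a,b\}$. By the triangle inequality,
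\[
d'(i,j)-d'(i',j)\ \le\ d'(i,v)-d'(i',v)\ \le\ d'(i,c)-d'(i',c).
\]
Exchanging $i$ and $i'$ gives the opposite inequality.
\end{proof}

\begin{lemma}\label{lm:fewfans}
For each $i\in T$, any family of pairwise disjoint intervals that avoid $i$ and are not plain for $i$ has $\Ot(1)$ members.
\end{lemma}
\begin{proof}
As an edge set, $Z_i(a,b)$ is the symmetric difference of the fans $Z_i(j,j+1)$ for $a\le j<b$. So an interval that is not plain contains a pair $[j,j+1]$ that is not plain. There are $\Ot(1)$ anchors and segments. It thus suffices to show that the fans $Z,Z'$ of two different consecutive pairs of one segment have disjoint insides.

Suppose that an edge $g$ of $Z'$ is inside $Z$. The spine edge of $Z'$ is outside $Z$, so $g$ lies on exactly one of the two shortest paths that define $Z'$. Both of these paths end on or outside $Z$. The one containing $g$ therefore meets $Z$ after $g$. Let $v$ be the vertex at which the two paths defining $Z$ separate. The shortest path from $i$ to any vertex of $Z$ consists of $\pi'(i,v)$ followed by edges of $Z$. Hence $g\in\pi'(i,v)$, and $i$ is inside $Z$. But then the other path defining $Z'$ also meets $Z$, and so also contains $g$. This is a contradiction.

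By symmetry, no edge of $Z$ is inside $Z'$. The inside of $Z$ is connected and avoids $Z'$, and it borders the spine edge of $Z$, which is outside $Z'$. So it lies outside $Z'$.
\end{proof}

\subsection{Repairing the rows}

Consider one increase. For $i\in T$, let $D_i$ be the set of $j\in T$ for which $d'(i,j)$ is touched. By Corollary~\ref{cor:touched}, it consists of $\Ot(1)$ intervals, which we find from the old row. Only these entries of the row need to be replaced.

We first update the structure of Lemma~\ref{lm:probe}. We then process the rows in order along each segment. Let $i^-$ be the predecessor of $i$ in its segment, if there is one. Its row is already up to date. We cut $i$ and $i^-$ out of the intervals of $D_i$ as singletons, and call the following procedure on each resulting interval.

\begin{quote}
\textsc{Fill}$(i,[a,b])$:
\begin{enumerate}[noitemsep]
\item Probe $(i,a)$ and $(i,b)$. If $a=b$, return this entry.
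\item If $[a,b]$ is plain for $i$ and $w_i(a)=w_i(b)=x$, return $d'(i,x)+d(x,\cdot)$ restricted to $[a,b]$.
\item If $i^-$ exists, $[a,b]$ is plain for both $i$ and $i^-$, and $d'(i,\cdot)-d'(i^-,\cdot)$ has the same value $c$ at $a$ and $b$, return $c+d'(i^-,\cdot)$ restricted to $[a,b]$.
\item Otherwise, recurse on the two halves of $[a,b]$ and concatenate the results.
\end{enumerate}
\end{quote}

The output is correct by Lemma~\ref{lm:certify}. Each call makes two probes and does $\Ot(1)$ further work.

\begin{lemma}\label{lm:calls}
During $t$ increases, \textsc{Fill} is called $\Ot(s^7+ts^4)$ times.
\end{lemma}
\begin{proof}
Call an interval a \emph{run} of row $i$ if $w_i$ is constant on it, or if $i^-$ exists and $d'(i,\cdot)-d'(i^-,\cdot)$ is constant on it. A subinterval of a run is a run. For $S\subseteq T$, let $\rho_i(S)$ be the least number of runs that partition $S$, and put $\Phi=\sum_{i\in T}\rho_i(T)$. By~\eqref{eq:product} and Lemma~\ref{lm:envelope}, $w_i$ changes $\Ot(|K|)$ times along $T$. Hence $0\le\Phi\le\Ot(s^7)$.

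Fix an increase, and use the superscripts ``old'' and ``new'' for values before and after it. A call recurses only if its interval is not a run, or is not plain for $i$ or $i^-$. The intervals at one level of the recursion are disjoint. By Lemma~\ref{lm:fewfans}, row $i$ therefore causes $\Ot(1+\rho_i^{\mathrm{new}}(D_i))$ calls.

Let $U=T\setminus(D_i\cup D_{i^-})$, where $D_{i^-}=\emptyset$ if $i^-$ does not exist. On $U$ the two rows and the winners are unchanged, and hence so is $\rho_i(U)$. On $D_i\cap D_{i^-}$ the difference of the two old rows is constant, by~\eqref{eq:touched}. Using singletons for the symmetric difference, we get
\[
\rho_i^{\mathrm{old}}(T)\le\rho_i(U)+|D_i\,\triangle\, D_{i^-}|+\Ot(1).
\]
Cutting an optimal new partition of $T$ at the $\Ot(1)$ ends of the intervals of $D_i$ and $D_{i^-}$ gives
\[
\rho_i^{\mathrm{new}}(T)\ge\rho_i(U)+\rho_i^{\mathrm{new}}(D_i)-\Ot(1).
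\]
For each $j$, the rows $i$ with $j\in D_i$ form $\Ot(1)$ intervals, by Corollary~\ref{cor:touched} for columns. Thus $\sum_i|D_i\,\triangle\, D_{i^-}|=\Ot(|T|)$. Subtracting the two inequalities and summing over $i$ yields
\[
\sum_{i\in T}\rho_i^{\mathrm{new}}(D_i)\le\Phi^{\mathrm{new}}-\Phi^{\mathrm{old}}+\Ot(s^4).
\]
Summing over the $t$ increases proves the lemma.
\end{proof}

\subsection{Bounding time and space}

\begin{proof}[Proof of Lemma~\ref{lm:window}]
Recomputing $A$ takes $\Ot(ts^6)$ time in total, and maintaining the probe structure takes $\Ot(s^8+ts^6)$. By Lemmas~\ref{lm:probe} and~\ref{lm:calls}, the calls to \textsc{Fill} take $\Ot(s^2(s^7+ts^4))=\Ot(s^9+ts^6)$ time.

Each row of $H'$ is a concatenation of $\Ot(s^3)$ shifted parts of rows of $H$. The nodes of Lemma~\ref{lm:vectors} are unique, so the row has only $\Ot(s^3)$ nodes that do not occur in the table of $H$, however it was computed. The rows therefore take $\Ot(s^7)$ additional space. So do $A$ and the probe structure.
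\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:increase}]
We keep the table of every region of every piece $P\subseteq Q$, and one structure of Lemma~\ref{lm:window} for every window. The table of a leaf has constant size. In the first region $H_0$ of $P$, the two children are joined by a single link. Each row or column of $H_0$ is therefore a concatenation of $\Ot(1)$ shifted parts of rows or columns of the children, and the table of $H_0$ is computed in $\Ot(k_P)$ time.

A piece $P$ has at most $s=\lceil k_P^{1/4}\rceil$ windows. Its construction time and space are thus $\Ot(s^8)=\Ot(k_P^2)$, which sums to $\Ot(\mu(Q))$.

An increased dart lies in $O(\log n)$ pieces, which have $\Ot(r^{1/8})$ regions. Before changing anything, we compute the distances required by Lemma~\ref{lm:window} in these regions. By Corollary~\ref{cor:cone}, this takes $\Ot(r^{5/8})$ time. We then update the tables of these regions from the bottom up. A piece $P$ that receives $t_P$ increases costs
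\[
\Ot\big(s\,(s^9+t_Ps^6)\big)=\Ot\big(k_P^{5/2}+t_P\,k_P^{7/4}\big).
\]
Since $k_P=\Ot(\sqrt r)$ and $\sum_Pt_P=O(t\log n)$, the total is $\Ot(\mu(Q)\,r^{1/4}+t\,r^{7/8})$.
\end{proof}

\section{A Fully Dynamic Exact Distance Oracle}\label{sec:oracle}

We now prove Theorem~\ref{thm:tradeoff}, and with it Theorem~\ref{thm:main}.

\Tradeoff*

A \emph{top piece} is a small piece with no small proper ancestor. Since $r\ge9$, every leaf is small, so the top pieces partition the vertices.

\begin{lemma}\label{lm:top}
The top pieces have $\Ot(n/\sqrt r)$ terminals in total.
\end{lemma}
\begin{proof}
The total is $\sum_P2|\Gamma(P)|=\sum_PO(\sqrt{|P|})$, taken over the proper ancestors $P$ of top pieces. Each of them has $|P|>r$ or $b(P)>\sqrt r$. In both cases $\sqrt{|P|}\le(|P|+b(P)^2)/\sqrt r$. By Lemma~\ref{lm:decomp}, the sum of $|P|+b(P)^2$ over all pieces is $\Ot(n)$.
\end{proof}

\subsection{Processing an update}

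If the updated dart lies between two top pieces, we simply record its new weight. Otherwise it lies in a top piece $Q$. The updates of $Q$ are divided into \emph{phases} of $\lceil r^{3/8}\rceil$ updates. At the start of a phase, we build the structure of Theorem~\ref{thm:increase} for $Q$ with the current weights. We call its tables the \emph{base tables}.

When a dart is updated, we raise its weight in this structure to $\infty$, unless it is $\infty$ already. We then discard the previous \emph{current tables} of $Q$ and its descendants, and derive new ones from the base tables. To do so, we take the darts updated during this phase one at a time, and lower each to its true weight.

Consider lowering $e=(p,p')$ to length $\ell'$. For each of the $O(\log n)$ pieces $P\subseteq Q$ containing $e$, we first compute the vectors $d_P(\cdot,p)$ and $d_P(p',\cdot)$ by Corollary~\ref{cor:cone}. The new row of a terminal $i$ of $P$ is then
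\[
\min\big\{d_P(i,\cdot),\ d_P(i,p)+\ell'+d_P(p',\cdot)\big\}.
\]
By Lemmas~\ref{lm:unimodal} and~\ref{lm:vectors}(d), it is obtained in $\Ot(1)$ time. Columns are treated symmetrically. Lowering one dart thus takes $\Ot(\sqrt r)$ time and leaves the base tables intact. A piece that contains no updated dart uses its base table as its current table.

\subsection{Answering a query}

Given $u$ and $v$, start with the top pieces, and repeatedly replace a non-leaf piece containing $u$ or $v$ by its children. By Lemma~\ref{lm:top}, the resulting pieces have $\Ot(n/\sqrt r+\sqrt r)=\Ot(n/\sqrt r)$ terminals. Apply Lemma~\ref{lm:dijkstra} to their current tables, listing the leaves of $u$ and $v$ and the links between the pieces explicitly. A path can enter or leave a piece only through a terminal, so this computes $d_G(u,v)$ in $\Ot(n/\sqrt r)$ time. We report $\infty$ if its first coordinate is positive, and its second coordinate otherwise.

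\subsection{Bounding update time and space}

The preprocessing time and the space are $\Ot(n+\sum_Q\mu(Q))=\Ot(n)$, where $Q$ ranges over the top pieces. This includes the current tables, since each has $O(k_P^2)$ entries.

An update lowers at most $\lceil r^{3/8}\rceil$ darts, which takes $\Ot(r^{7/8})$ time. By Theorem~\ref{thm:increase}, the base tables of $Q$ cost $\Ot(r^{7/8})$ per update, plus $\Ot(\mu(Q)\,r^{1/4})$ per phase. Over the first phases of all top pieces, the latter term sums to $\Ot(nr^{1/4})$. For each later phase it is $\Ot(r^{5/4})$, and we charge it to the updates of the preceding phase of the same piece, at $\Ot(r^{7/8})$ each. The total time for $t$ updates is $\Ot(nr^{1/4}+t\,r^{7/8})$. This completes the proof of Theorem~\ref{thm:tradeoff}. \qed

\appendix
\section{Omitted Proofs}

\subsection{Proof of the Decomposition Lemma}\label{app:decomp}

\Decomp*

We use Miller's theorem~\cite{Miller86} in the following form. Consider a $2$-connected plane graph with $N$ vertices and faces of bounded size. Suppose its faces have non-negative weights, none exceeding $2/3$ of the total. Then one can find in linear time a simple cycle of length $O(\sqrt N)$ with at most $2/3$ of the weight on each side.

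\begin{proof}
(1) We split a piece $P$ with $N\ge2$ vertices into two connected parts of size at most $3N/4$, cutting $O(\sqrt N)$ edges. This is immediate if $N\le3$, or if some bridge has at least $N/4$ vertices on each side. Otherwise, orient each bridge towards its larger side. Some $2$-edge-connected component $C$ has no outgoing bridge, so each part hanging from $C$ has fewer than $N/4$ vertices. Degrees are at most $3$ and $N\ge4$, so $C$ is not a single vertex. By the degree bound again, $C$ is $2$-connected and each of its vertices carries at most one hanging part.

Give each vertex of $C$ weight one plus the size of its hanging part, which is at most $2N/3$. Apply Miller's theorem to the dual of $C$ with every edge subdivided once. Its faces have size at most $6$. A simple cycle of the dual cuts $C$ into two connected parts, and each hanging part goes with its vertex. This takes $O(N)$ time, and recursion gives~(1).

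(2) Both children of $P$ are connected, so $\Gamma(P)$ is a simple cycle in the dual of $P$. Draw it as a closed curve that separates the children, and order the seam along this curve. Call a face of $P$ a \emph{hole} if it is not a face of $G$. The vertices outside $P$ are partitioned into $O(\log n)$ connected pieces, namely the siblings of $P$ and of its ancestors. Each of them lies in one face of $P$, and each hole contains one of them because $P$ is induced. So there are $O(\log n)$ holes.

Cut the order of the seam at one arbitrary place and wherever the curve passes through a hole. For each resulting part, draw the two spines alongside the curve, one on each side. The stubs and links leave them as required. Spine edges of $\Gamma(P)$ run only through faces of $G$ whose whole boundary is in $P$, and the curve visits each such face at most once. If the spines of two pieces used the same face, each piece would contain an edge of the other's seam, and the pieces would be equal. Hence $G^+$ is plane.

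(3) Every edge leaving a piece $Q$ lies in the seam of a proper ancestor $P$. Let $P_1$ be the child of $P$ containing $Q$. The vertices of $P_1$ are partitioned into $Q$ and $O(\log n)$ other connected pieces, all on one side of the curve of $\Gamma(P)$. Label each edge of $\Gamma(P)$ by the piece containing its end in $P_1$. By planarity, the labels have no subsequence $x,y,x,y$, so they form $O(\log n)$ constant stretches. The cuts made in~(2) add $O(\log n)$ more. Summing over the ancestors gives~(3).

(4) Let $\beta_h$ be the Euclidean norm of the vector of values $b(P)$, over the pieces $P$ at depth $h$ below $Q$. The edges leaving $P$ are divided between its children, which does not increase the norm. In addition, each child gains $|\Gamma(P)|=O(\sqrt{|P|})$ edges. Pieces of equal depth are disjoint, so $\beta_{h+1}\le\beta_h+O(\sqrt{|Q|})$. Hence $\beta_h\le b(Q)+O(\sqrt{|Q|}\log n)$ for every $h$. Summing $k_P^2=O(b(P)^2+|P|)$ over the $O(\log n)$ depths gives~(4).
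\end{proof}

\end{document}
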